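\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\nub}{nub}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\St}{St}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\Hr}{\mathcal H_\pi}
\newcommand{\scl}{\mathfrak s}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
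\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\title{Nebbia's CCR conjecture beyond trees:\\ Gelfand pairs and uniform admissibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and main results}

A totally disconnected locally compact (t.d.l.c.) group $G$ is \textbf{uniformly admissible} if, for each compact open subgroup $U\leq G$, the dimension of the space $\Hr^U$ of $U$-invariant vectors is bounded independently of the irreducible unitary representation $\pi$. Such a group is CCR, and therefore of Type~I. Bernstein proved that reductive groups over non-Archimedean local fields have this property \cite{Ber74}. A second source of examples comes from trees. Following Ol'shanskii's work on the full automorphism group of a regular tree \cite{Ols77}, Nebbia made the following prediction \cite{Neb99}. Here a tree is \textbf{thick} if no vertex has degree less than $3$.

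\begin{conjecture*}[Nebbia]
If $T$ is a thick locally finite tree, the closed subgroups of $\Aut(T)$ that are $2$-transitive on $\partial T$ are CCR.
\end{conjecture*}

Amann treated the groups with the Tits independence property \cite{Ama03}. Semal proved that Radu groups are uniformly admissible, which settles the conjecture when the degrees of $T$ lie in a set of density one \cite[Chapter 6]{Sem23}. Very recently, Houdayer and Morando proved the full conjecture, again with uniform admissibility as the conclusion \cite{HM26}. Converse statements were obtained in \cite{Neb99,HR19,CKM23}.

Bernstein's proof uses the congruence subgroups of an algebraic group. That of Houdayer and Morando uses the splitting of the group von Neumann algebra as an amalgamated free product, which is provided by the tree. The two families of groups nevertheless share an abstract feature. They have a compact subgroup $K$ such that $(G,K)$ is a \textbf{Gelfand pair}, meaning that the convolution algebra $C_c(K\backslash G/K)$ is commutative. Equivalently, $\dim \Hr^K\leq 1$ for every irreducible $\pi$. On its face, this condition says nothing about the representations without $K$-invariant vectors.

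\begin{problem*}
Determine whether the existence of a Gelfand pair is enough to imply uniform admissibility.
\end{problem*}

Monod showed that a group with a Gelfand pair has a cocompact amenable subgroup, and classified the pairs arising from non-positively curved spaces \cite{Mon20}. He also showed that a discrete group with a Gelfand pair is a directed union of virtually abelian groups, and he singles out non-discrete t.d.l.c.\ groups as the main remaining difficulty \cite{Mon26}. Our main result solves the problem for all compactly generated t.d.l.c.\ groups, with no geometric or algebraic hypothesis.

\begin{theoremletter}\label{thmA}
Let $G$ be a compactly generated t.d.l.c.\ group admitting a Gelfand pair $(G,K)$. Then $G$ is uniformly admissible. In particular, $G$ is CCR and of Type~{\rm I}.
\end{theoremletter}

Theorem \ref{thmA} contains Nebbia's conjecture in the form proved by Houdayer and Morando: take for $K$ a vertex stabiliser. It also contains Bernstein's theorem: take for $K$ a special maximal compact subgroup. Neither result is used in the proof. The theorem applies equally to every closed, type-preserving, strongly transitive group of automorphisms of a locally finite thick Euclidean building, irreducible or not (see \cite{CC15}), and to every extension of any of these groups by a profinite kernel.

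\begin{remark*}
Neither hypothesis on $G$ can be dropped. In the next two examples $K$ is the centre and $G/K$ is abelian, so that $(G,K)$ is a Gelfand pair.
\begin{enumerate}[label=(\roman*)]
\item The discrete Heisenberg group built on $\bigoplus_{\mathbb N}\mathbb F_p$ is not virtually abelian. It is therefore not of Type I \cite{Tho68}.
\item The central extension of $\Z^2$ by the circle, in which the commutator of the two generators is an irrational rotation, is compactly generated. Its $C^*$-algebra maps onto an irrational rotation algebra, so it is not of Type I.
\end{enumerate}
The finite Heisenberg groups show in addition that the bound in Theorem \ref{thmA} cannot depend on $[K:U]$ alone. Our proof does not make this bound explicit, and we do not know whether commutativity can be weakened to a polynomial identity.
\end{remark*}

The proof of Theorem \ref{thmA} has two steps. The first one recovers part of the structure of a reductive group from the Gelfand condition.

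\begin{theoremletter}\label{thmB}
Let $G$ be a compactly generated t.d.l.c.\ group and $K$ be a compact open subgroup such that $(G,K)$ is a Gelfand pair.
\begin{enumerate}[label=(\roman*)]
\item For every $x\in G$ we have $G=KP_x^+$, where $P_x^+$ is the group of those $g\in G$ for which $\{x^{-n}gx^n:n\geq 0\}$ is relatively compact.
\item There are a compact set $C\subseteq G$ and a closed subgroup $A\leq G$ with $G=CAC$, such that $A$ is finitely generated abelian modulo a compact normal subgroup.
\end{enumerate}
\end{theoremletter}

The second step follows the plan of Jacquet and Bernstein, which separates cusp forms from what is seen by proper Levi quotients. In the absence of congruence subgroups, Bernstein's uniform estimate on cuspidal representations is not available. We replace it by a finiteness property of the identities of matrices (Proposition \ref{finite}), thanks to which only finitely many cusp forms need to be controlled.

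For trees, the same separation combined with an induction theorem of Weissman \cite{Wei19} gives a short proof of an explicit bound. It is the analogue of Harish-Chandra's multiplicity bound for semisimple Lie groups.

\begin{theoremletter}\label{thmC}
Let $T$ be a thick locally finite tree, $G\leq \Aut(T)$ be closed and $2$-transitive on $\partial T$, and $K$ be the stabiliser of a vertex of maximal degree. Let $\pi$ be an irreducible unitary representation of $G$. Then each irreducible representation $\sigma$ of $K$ occurs at most $\dim\sigma$ times in $\pi$. Consequently, $\dim\Hr^U\leq [K:U]$ for every open subgroup $U\leq K$.
\end{theoremletter}

\subsection*{Structure of the paper}
Section \ref{prelim} collects the known results that we use, and Section \ref{dyn} proves two lemmas valid in every t.d.l.c.\ group. Section \ref{bal} introduces balanced groups, a class containing the groups of Theorem \ref{thmA} and stable under Levi quotients. Theorems \ref{thmB}, \ref{thmA} and \ref{thmC} are proved in Sections \ref{cartan}, \ref{adm} and \ref{trees} respectively.

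\section{Preliminaries}\label{prelim}

From now on, all locally compact groups are second-countable and totally disconnected. Second-countability is harmless for our theorems. Indeed, the quotient of a compactly generated group by the normal core of a compact open subgroup $U$ is second-countable, and this core acts trivially in every irreducible $\pi$ with $\Hr^U\neq 0$. We say \textbf{bounded} for relatively compact.

\subsection{Tidy subgroups and Levi quotients}

For $x\in G$ we set
\[
P_x^\pm=\{g:(x^{\mp n}gx^{\pm n})_{n\geq0}\text{ is bounded}\},\qquad
\con_x^\pm=\{g: x^{\mp n}gx^{\pm n}\to 1\text{ as }n\to+\infty\}.
\]
We let $N_x^\pm$ be the closure of $\con_x^\pm$ and $\Lev(x)=P_x^+\cap P_x^-$. The index $x$ is dropped when it is clear. For a compact open subgroup $V$ we set
\[
V_\pm=\bigcap_{n\geq0}x^{\pm n}Vx^{\mp n},\qquad V_0=V_+\cap V_-,\qquad V_{\pm\pm}=\bigcup_{n\geq 0}x^{\pm n}V_\pm x^{\mp n}.
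\]
The \textbf{scale} $\scl(x)$ is the minimum over $V$ of $[V:V\cap x^{-1}Vx]=|V\backslash VxV|$, and $V$ is \textbf{tidy} for $x$ if it attains the minimum. We use the following facts. The first two are due to Willis \cite{Wil94,Wil01}, the third to M\"oller \cite{Mol02}, and the last to Baumgartner and Willis \cite[Section 3]{BW04}.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} The groups $P^\pm$ are closed. Every compact open subgroup contains a compact open subgroup $W$ with $W=W_-W_+$.
\item\label{T2} If $V$ is tidy for $x$, then $V=V_+V_-=V_-V_+$, the groups $V_{++}$ and $V_{--}$ are closed, $V\cap P^\pm=V_\pm$, and $V$ is tidy for all powers of $x$. Finite intersections of tidy subgroups are tidy.
\item\label{T3} For every compact open $V$ we have $\scl(x)=\lim_n |V\backslash Vx^nV|^{1/n}$.
\item\label{T4} The group $\con^\pm$ is normal in $P^\pm$ and $P^\pm=\con^\pm\Lev(x)$. Both groups $N^\pm\cap \Lev(x)$ equal the intersection $\nub(x)$ of all the subgroups tidy for $x$.
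\end{enumerate}

If $g\in P^\pm$, the accumulation points of $(x^{\mp n}gx^{\pm n})_{n\geq 0}$ lie in $\Lev(x)$. If $V$ is tidy, then $N^+\subseteq V_{++}$, and
\begin{equation}\label{eqH}
\text{each element of $V_{++}$ lies in a compact subgroup $H$ with $x^{-1}Hx\subseteq H$.}
\end{equation}

We call $L(x)=\Lev(x)/\nub(x)$ the \textbf{Levi quotient} of $x$, and we write $\bar l$ for the image of $l\in\Lev(x)$. By \ref{T4} and the open mapping theorem, $l\mapsto\bar l$ extends to continuous open homomorphisms $q^\pm:P^\pm\to L(x)$ with kernels $N^\pm$. As $V$ runs over the tidy subgroups, the images of $V_0=V\cap\Lev(x)$ form a basis of identity neighbourhoods of $L(x)$. They are compact open subgroups normalised by $\bar x$. For any such subgroup $W$, conjugation by $\bar x$ has finite orbits on $L(x)/W$. Hence
\begin{equation}\label{eqfact}
\bar x^{\pm n!}\,l\,\bar x^{\mp n!}\longrightarrow l\qquad\text{for all } l\in L(x).
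\end{equation}

\subsection{Toral subgroups}

We say that a closed subgroup $A\leq G$ is \textbf{toral} if it has a compact open normal subgroup with finitely generated abelian quotient. We need two theorems on groups of automorphisms.

The first is \cite[Theorem 4.9]{SW13}. If a group of automorphisms of $G$ has a normal subgroup that preserves a compact open subgroup, and if the quotient is finitely generated nilpotent, then some compact open subgroup is tidy for all its elements.

The second is in \cite[Section 6]{Wil04}. If a finitely generated group of automorphisms has a common tidy subgroup, then it admits non-zero homomorphisms $\rho_1,\dots,\rho_p$ to $\Z$ such that, for some integers $t_j\geq2$,
\begin{equation}\label{eqscale}
\scl(a)=\prod_{j=1}^p t_j^{\max(\rho_j(a),0)}.
\end{equation}

\begin{lemma}\label{toral}
Each toral subgroup is contained in a toral subgroup $A$ with the following properties. Some compact open subgroup $V$ is tidy for all elements of $A$; the group $M=\bigcap_{a\in A}aVa^{-1}$ is contained in $A$ and $A/M$ is finitely generated abelian; and \eqref{eqscale} holds on $A$ for some non-zero homomorphisms $\rho_j:A/M\to\Z$.
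\end{lemma}
\begin{proof}
Write the given group as $A_1M_0$, where $A_1$ is finitely generated and $M_0$ is compact and normal with abelian quotient. As $M_0$ normalises a compact open subgroup, there is a common tidy subgroup $V$. The elements of $M_0$ have scale $1$, so they normalise $V$. Since $VM_0aVM_0=VM_0aV$ for $a\in A_1M_0$, the group $VM_0$ is also a common tidy subgroup. We may thus assume that $M_0\leq V$.

Let $M=\bigcap_{a\in A_1}aVa^{-1}$ and $A=A_1M$. For $a\in A_1$ and $m\in M$ we have $V(am)^nV=Va^nV$. By \ref{T3}, $\scl(am)=\scl(a)$ and $V$ is tidy for $am$. Formula \eqref{eqscale} holds on $A_1$ and forces the $\rho_j$ to vanish on $A_1\cap M$. They therefore define homomorphisms on $A/M$, and the formula holds on $A$.
\end{proof}

\subsection{Hecke algebras and cusp forms}

Let $e_U$ be the Haar probability measure of a compact subgroup $U$, and identify $g\in G$ with its Dirac mass. The measures $ge_U$, with $U$ compact open, span a $*$-algebra $\D(G)$ under convolution, the \textbf{Hecke algebra}. Each of its elements lies in $\D(G,U)=e_U\D(G)e_U$ for all small enough $U$. The irreducible unitary representations separate its elements. We identify $\D(G)e_U$ with the space $\C[G/U]$ of finitely supported functions. The $G$-endomorphisms of this space are the right multiplications by elements of $\D(G,U)$.

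Let $\St_{2k}$ be the standard polynomial of degree $2k$. We use the classical method of Kaplansky and Godement \cite{God52}, which is also used in \cite{HM26}, in the following form.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Let $e\in\D(G)$ be a projection and $\pi$ be irreducible. If $\pi(e\D(G)e)$ satisfies $\St_{2k}$, then $\dim\pi(e)\Hr\leq k$. Indeed, this algebra is strongly dense in the bounded operators on $\pi(e)\Hr$, and $\Mat_{k+1}(\C)$ does not satisfy the multilinear identity $\St_{2k}$.
\item\label{P2} The endomorphism algebra of a module with $k$ generators over a commutative algebra $R$ satisfies $\St_{2k}$, and so does its opposite. Indeed, it is a subquotient of $\Mat_k(R)$, so the Amitsur--Levitzki theorem applies.
\end{enumerate}

Let $x\in G$ and let $W$ be a compact open subgroup. The space $\C[N_x^-\backslash G/W]$ of $N_x^-$-coinvariants of $\C[G/W]$ carries commuting actions of $L(x)$ on the left and of $\D(G,W)$ on the right. We let $I_x(W)\subseteq\D(G,W)$ be its annihilator. This ideal consists of the cusp forms in the direction of $x$. The next two lemmas are Jacquet's arguments, transposed to our setting.

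\begin{lemma}\label{vanish}
Let $f\in I_x(W)$, $t\in\D(G)$ and $V$ be a compact open subgroup. Then $e_Vx^ntf=0$ for all large $n$.
\end{lemma}
\begin{proof}
The element $tf=(te_W)f$ vanishes in the coinvariants. It is thus a finite linear combination of elements $(u-1)ge_W$ with $u\in N^-$ and $g\in G$. The stabiliser of $ge_W$ is open, so we may take $u\in\con^-$. Then $e_Vx^n(u-1)=e_V(x^nux^{-n}-1)x^n=0$ for large $n$.
\end{proof}

\begin{lemma}\label{quotientPI}
Suppose that $P_x^-$ is cocompact and that $L(x)$ is uniformly admissible. Then $\D(G,W)/I_x(W)$ satisfies all the polynomial identities of $\Mat_m(\C)$ for some $m\geq1$.
\end{lemma}
\begin{proof}
The group $L=L(x)$ acts on $N^-\backslash G/W$ with finitely many orbits and compact open stabilisers. Hence $\C[N^-\backslash G/W]$ is a direct summand of $\C[L/U]^k$ for some $k$ and some compact open $U\leq L$. It follows that $\D(G,W)/I_x(W)$ embeds in a corner of $\Mat_k(\D(L,U))$. The latter algebra has a separating family of representations of bounded dimension.
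\end{proof}

\section{Two lemmas on conjugation}\label{dyn}

This section provides the two tools that convert information on double cosets into information on the groups $\Lev(x)$ and $P_x^\pm$. Here $G$ is arbitrary.

We say that $x,y\in G$ are \textbf{parallel}, and write $x\parallel y$, if $\{x^{-n}y^n:n\in\Z\}$ is bounded. This is an equivalence relation preserved by conjugation, and $\Lev(x)$ is the stabiliser of the class of $x$. Part (i) of the next lemma is due to Caprace, Reid and Willis \cite{CRW14}. We include a proof based on M\"oller's graphs \cite{Mol02}.

\begin{lemma}\label{shadow}
Let $V$ be tidy for $x$.
\begin{enumerate}[label=(\roman*)]
\item Every $x'\in VxV$ is parallel to $vxv^{-1}$ for some $v\in V$.
\item For every compact set $Y\subseteq G$, there is a compact set $C$ such that
\[\{g\in G: g^{-1}VxVg\cap Y\neq\varnothing\}\subseteq V\Lev(x)\,C.\]
\end{enumerate}
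\end{lemma}
\begin{proof}
(i) Consider the directed graph on $G/V$ with arrows $gV\to gxV$ for $g\in G$. The group $V_-$ fixes $x^{-n}V$ for all $n\geq0$. It is transitive on the arrows leaving $V$, since $VxV=V_-V_+xV=V_-xV$. By induction, $G$ is transitive on the directed paths of each finite length. Both $(x^nV)_{n\in\Z}$ and $(x'^nV)_{n\in\Z}$ are directed paths. By compactness, some $v\in V$ satisfies $vx^nV=x'^nV$ for all $n\in\Z$, and then $x'\parallel vxv^{-1}$.

(ii) Cover $Y$ by finitely many sets $W_jy_jW_j$, with $W_j$ tidy for $y_j$. Suppose that $g^{-1}x'g\in W_jy_jW_j$ for some $x'\in VxV$. By (i), there are $v\in V$ and $w\in W_j$ such that $h=v^{-1}gw$ satisfies $h^{-1}xh\parallel y_j$. The elements $h$ with this last property form a single coset $\Lev(x)h_j$. Hence $g\in V\Lev(x)h_jW_j$.
\end{proof}

\begin{lemma}\label{closing}
Let $x\in G$. Suppose that $k_n\to+\infty$, $y_n\to y$ and $z_n=x^{-k_n}y_nx^{k_n}\to z$. Then $y\in P^+$ and $z\in P^-$. If $(k_n)$ is a subsequence of $(n!)$, then moreover $q^+(y)=q^-(z)$.
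\end{lemma}
\begin{proof}
Let $V$ be tidy for $x$ and let $\omega_0$ be the base point of the Hausdorff space $G/V_{++}$. The formula $\theta(g\omega_0)=xgx^{-1}\omega_0$ defines a homeomorphism with $\theta(g\omega)=xgx^{-1}\theta(\omega)$. We first show that $\eta=y\omega_0$ is a periodic point of $\theta$.

The compact sets $\theta^k(V\omega_0)=x^kV_-x^{-k}\omega_0$ decrease to $V_0\omega_0=\{\omega_0\}$. Put $Q=zV\omega_0$. For large $n$ we have $z_nV=zV$, whence $\theta^{k_n}(Q)=y_n\theta^{k_n}(V\omega_0)$. So every neighbourhood of $\eta$ contains $\theta^{k_n}(Q)$ for all large $n$.

By \ref{T1}, choose a compact open $W\leq zVz^{-1}$ with $W=W_-W_+$. For $k\geq0$, the set $\theta^k(Q)$ is invariant under $x^kWx^{-k}$, and thus under $W_+$. It follows that $W_+$ fixes $\eta$. Choose $0\leq k<k'$ such that $\theta^k(Q)$ and $\theta^{k'}(Q)$ lie in the open orbit $W\eta=W_-\eta$, and put $j=k'-k$. Then $W\eta=W\theta^k(Q)=W_-\theta^k(Q)$, so that
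\[\theta^j(W\eta)=x^jW_-x^{-j}\,\theta^{k'}(Q)\subseteq W\eta .\]
Thus the compact sets $E_i=\theta^{ij}(W\eta)$ decrease. Each $E_i$ is an orbit of $x^{ij}W_-x^{-ij}$, so $E=\bigcap_iE_i$ is an orbit of $W_0$. Moreover $\theta^j(E)=E$.

Choose $r$ with $k_n\equiv k+r \pmod j$ for infinitely many $n$. For these $n$ we have $\theta^{k_n-r}(Q)\subseteq E_{i_n}$ with $i_n\to\infty$. Hence $\theta^{-r}(\eta)\in E$. The group $W_0$ fixes $\eta$ and is normalised by $x$, so it fixes $\theta^{-r}(\eta)$. Therefore $E=\{\theta^{-r}(\eta)\}$, and $\theta^j(\eta)=\eta$.

This means that $x^{-j}yx^j=yu$ with $u\in V_{++}$. If $H\ni u$ is as in \eqref{eqH}, then $x^{-ij}yx^{ij}\in yH$ for all $i\geq0$. Thus $y\in P^+$. Replacing $x$ by $x^{-1}$ gives $z\in P^-$.

Now let $(k_n)$ be a subsequence of $(n!)$. After extraction, $x^{-k_n}yx^{k_n}$ converges to some $l\in\Lev(x)$, and $\bar l=q^+(y)$ by \eqref{eqfact}. Let $V$ be any tidy subgroup. As $y^{-1}y_n\in V_+V_-$ for large $n$, the element
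\[l^{-1}z=\lim_n x^{-k_n}(y^{-1}y_n)x^{k_n}\]
lies in the closed set $V_+V_{--}$. It also lies in $P^-$, and $V_+\cap P^-=V_0$, so $l^{-1}z\in V_{--}$. The sequence $x^{n!}l^{-1}zx^{-n!}$ therefore accumulates at a point of $V_0$. By \eqref{eqfact}, $q^-(l^{-1}z)\in q^-(V_0)$. Since $V$ was arbitrary, $q^-(z)=\bar l$.
\end{proof}

\section{Balanced groups and their Levi quotients}\label{bal}

Our proofs are inductions over Levi quotients. In this section we isolate a form of the Gelfand condition that passes to these quotients, together with a quantity that measures the progress of the induction.

\begin{definition}
A \textbf{balanced group} is a group $G$ equipped with compact open subgroups $K,K'$ and compact symmetric generating sets $S=KSK\supseteq K$ and $S'=K'S'K'\supseteq K'$ such that
\begin{equation}\label{eqbal}
SgK'=KgS'\qquad\text{for all } g\in G.
\end{equation}
Its \textbf{degree} is $\delta(G)=|S/K|$.
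\end{definition}

By induction, $S^rgK'=KgS'^r$ for all $r\geq1$.

\begin{example}\label{exGelfand}
Let $(G,K)$ be a Gelfand pair with $G$ compactly generated. Enlarging $K$ preserves the Gelfand condition, so we may assume that $K$ is open. Let $S\supseteq K$ be a compact, symmetric, $K$-bi-invariant generating set. The indicator functions of $S$ and $KgK$ commute, and comparing supports gives $SgK=KgS$. Thus $G$ is balanced, with $K'=K$ and $S'=S$.
\end{example}

\begin{proposition}\label{descent}
Let $G$ be balanced and $x\in G$.
\begin{enumerate}[label=(\roman*)]
\item We have $G=KP^+=P^-K'$.
\item The group $L(x)$ is balanced with respect to
\[\bar K=q^+(K\cap P^+),\quad \bar S=q^+(S\cap P^+),\quad \bar K'=q^-(K'\cap P^-),\quad \bar S'=q^-(S'\cap P^-).\]
\item We have $\delta(L(x))\leq\delta(G)$. In case of equality, $\con^+$ lies in the normal core of $K$.
\end{enumerate}
\end{proposition}
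\begin{proof}
(i) Let $y\in S^r$. For each $n$ there is $\kappa_n\in K$ with $x^{-n}(\kappa_n^{-1}y)x^n\in S'^r$. After extraction, Lemma \ref{closing} gives $\kappa\in K$ with $\kappa^{-1}y\in P^+$. Likewise, for $y\in S'^r$ there are $s_n\in S^r$ and $\kappa_n'\in K'$ with $x^{-n}s_nx^n=y\kappa_n'^{-1}$, and the lemma gives $y\in P^-K'$.

(ii) Let $g=s_1\cdots s_r\in P^+$ with $s_i\in S$. By (i), choose $g_i\in P^+\cap s_1\cdots s_iK$, with $g_0=1$ and $g_r=g$. Then $g_{i-1}^{-1}g_i\in S\cap P^+$. So $S\cap P^+$ generates $P^+$, and similarly $S'\cap P^-$ generates $P^-$. It remains to check \eqref{eqbal}.

Let $l\in\Lev(x)$ and $s\in S\cap P^+$. Write $slx^{n!}=\kappa_nlx^{n!}s_n'$ with $\kappa_n\in K$ and $s_n'\in S'$, that is,
\[x^{-n!}(l^{-1}\kappa_n^{-1}sl)x^{n!}=s_n'.\]
Let $(\kappa,s')$ be an accumulation point of $(\kappa_n,s'_n)$. Lemma \ref{closing} shows that $\kappa\in K\cap P^+$, that $s'\in S'\cap P^-$ and that $q^+(s)\bar l=q^+(\kappa)\bar l q^-(s')$. Hence $\bar S\bar l\subseteq\bar K\bar l\bar S'$.

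Conversely, for $s'\in S'\cap P^-$ write $lx^{n!}s'=s_nlx^{n!}\kappa_n'$ with $s_n\in S$ and $\kappa'_n\in K'$. Then $x^{-n!}(l^{-1}s_nl)x^{n!}=s'\kappa_n'^{-1}$, and the same argument gives $\bar l\bar S'\subseteq \bar S\bar l\bar K'$.

(iii) This is the usual argument on degrees of quotients of Cayley--Abels graphs. The set $(S\cap P^+)/(K\cap P^+)$ injects into $S/K$ and surjects onto $\bar S/\bar K$, which gives the inequality. In case of equality the surjection is bijective. For $u\in N^+\cap K$ and $s\in S\cap P^+$ we then have $usK=sK$, so $s^{-1}us\in N^+\cap K$. Thus $N^+\cap K$ is normal in $P^+$. Being open in $N^+$ and normalised by $x$, it contains $\con^+$. Since $G=P^+K$, it lies in every conjugate of $K$.
\end{proof}

An open subgroup $O$ is \textbf{commensurated} if, for each compact set $C$, we have $OC\subseteq C'O$ for some compact set $C'$. We say that $x$ is \textbf{$O$-periodic} if $x^k\in O$ for some $k\geq1$. The following subgroups play the role of the centre of a reductive group.

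\begin{definition}
A \textbf{pseudo-centre} of $G$ is an open commensurated subgroup $O$ that has arbitrarily small compact open normal subgroups $W$, all the quotients $O/W$ being finitely generated and virtually abelian. Its \textbf{rank} $\rk O$ is the integer $r$ such that these quotients are virtually $\Z^r$.
\end{definition}

Every compact open subgroup is a pseudo-centre of rank $0$.

\begin{lemma}\label{centre}
Let $G$ be balanced, $O$ be a pseudo-centre and $x\in G$. Then $\bar O=q^+(O\cap P^+)$ is a pseudo-centre of $L(x)$ of rank $\rk O$. If $x$ is not $O$-periodic, then $\bar O\langle\bar x^k\rangle$ is a pseudo-centre of $L(x)$ of rank $\rk O+1$ for some $k\geq1$.
\end{lemma}
\begin{proof}
The group $\bar O$ is open and commensurated. Let $W$ be a compact open normal subgroup of $O$. The set $W\backslash O/(O\cap P^+)$ injects into the finite set $W\backslash G/P^+$. Hence $\Gamma=(O\cap P^+)/(W\cap P^+)$ has finite index in $O/W$. The image of $O\cap N^+$ in $\Gamma$ is a torsion group by \eqref{eqH}, so it is finite. The quotient of $\Gamma$ by this image is $\bar O/q^+(W\cap P^+)$. This proves the first assertion.

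Now suppose that $x$ is not $O$-periodic. Then $\bar x$ is not $\bar O$-periodic. Otherwise $x^ju\in O$ for some $j\geq1$ and $u\in N^+$. With $H\ni u$ as in \eqref{eqH}, we get $(x^ju)^n\in x^{jn}H$, so that $x^{jn}\in OH$ for all $n\geq1$. As $OH$ is a finite union of right cosets of $O$, this would make $x$ $O$-periodic.

The group $\bar O$ is generated by finitely many cosets of a compact open subgroup normalised by $\bar x$. Conjugation by some power $\bar x^k$ fixes each of these cosets, so $\bar x^k$ normalises $\bar O$. Let $O'=\bar O\langle\bar x^k\rangle$.

If $W$ is a compact open normal subgroup of $\bar O$, then $W'=\bigcap_{n\in\Z}\bar x^{kn}W\bar x^{-kn}$ is normal in $O'$. It is open, since $\bar x$ normalises arbitrarily small open subgroups. The element $\bar x^k$ acts on the finitely generated group $\bar O/W'$ with finite orbits, hence with finite order. So $O'/W'$ is virtually $(\bar O/W')\times\Z$.

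Finally, the union $C_1$ of the $\langle\bar x\rangle$-conjugates of a compact set $C\subseteq L(x)$ is bounded. Thus $O'C\subseteq \bar OC_1\langle\bar x^k\rangle\subseteq C_2O'$ for a compact set $C_2$, and $O'$ is commensurated.
\end{proof}

\section{A Cartan decomposition}\label{cartan}

Our aim in this section is Theorem \ref{thmB}. We first cover a balanced group by bounded neighbourhoods of finitely many groups $\Lev(x)$. We then show that this process can be iterated only a bounded number of times.

\subsection{Covering by Levi subgroups}

The monotonicity argument below is modelled on that for the intersection numbers of a distance-regular graph.

\begin{proposition}\label{cover}
Let $G$ be balanced and $O$ be an open commensurated subgroup. There are a compact set $C$ and elements $x_1,\dots,x_k\in S$ (with $k\geq0$), none of which is $O$-periodic, such that
\[G=CO\cup\bigcup_{i=1}^kC\Lev(x_i)\,C.\]
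\end{proposition}
\begin{proof}
Let $B_0=KOK'$ and $B_n=S^nB_0$. By \eqref{eqbal}, we also have $B_n=B_0S'^n$. Define $d(g)=\min\{n:g\in B_n\}$. This function is left $K$-invariant and right $K'$-invariant. It changes by at most $1$ under left multiplication by $S$ or right multiplication by $S'$.

As $O$ is commensurated, each $B_n$ lies in finitely many left cosets of $O$, and $B_0B_0\subseteq B_c$ for some $c$. Hence $B_mB_n=S^mB_0B_0S'^n\subseteq B_{m+n+c}$, that is,
\begin{equation}\label{eqtri}
d(gh)\leq d(g)+d(h)+c.
\end{equation}

The compact sets
\[E_R=\{x\in S: d(x^j)\geq j-c\ \text{ for }1\leq j\leq R\}\]
decrease. No element of their intersection $E$ is $O$-periodic, because $d$ vanishes on $O$. Cover $E$ by finitely many open sets $V_ix_iV_i$, with $x_i\in E$ and $V_i$ tidy for $x_i$. By compactness, these sets cover $E_R$ for some $R\geq 1$. Put $m=2R\,|K\backslash S^R|$.

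Let $g\in G$ with $d(g)=n>m$. Choose $g=g_0,g_1,\dots,g_n$ with $g_{r+1}\in g_rS'$ and $d(g_r)=n-r$. Consider the functions
\[h_r:K\backslash S^R\to\{-R,\dots,R\},\qquad h_r(u)=d(ug_r)-d(g_r).\]
Since $d(ug_{r+1})\geq d(ug_r)-1$, we have $h_{r+1}\geq h_r$. This sequence of functions can change at most $m$ times, so $h_r=h_{r+1}$ for some $r\leq m$.

Let $\gamma=g_{r+1}$, so that $g\in\gamma S'^{m+1}$. By \eqref{eqbal}, the element $g_r\in\gamma S'$ can be written as $g_r=x\gamma\kappa'$ with $x\in S$ and $\kappa'\in K'$. In particular $\gamma^{-1}x\gamma\in S'$. The equality $h_r=h_{r+1}$ reads
\[d(ux\gamma)=d(u\gamma)+1\qquad\text{for all }u\in S^R.\]
Taking $u=1,x,\dots,x^{R-1}$, we obtain $d(x^j\gamma)=d(\gamma)+j$ for $j\leq R$. By \eqref{eqtri}, $x\in E_R$. So $x\in V_ix_iV_i$ for some $i$. Lemma \ref{shadow}(ii), with $Y=S'$, gives $\gamma\in V_i\Lev(x_i)C_i$ for a compact set $C_i$ that does not depend on $g$. Therefore
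\[G=B_m\cup\bigcup_i V_i\Lev(x_i)\,C_iS'^{m+1}.\qedhere\]
\end{proof}

\subsection{The rank is bounded by the degree}

\begin{proposition}\label{rank}
Every pseudo-centre $O$ of a balanced group $G$ satisfies $\rk O\leq\delta(G)$.
\end{proposition}
\begin{proof}
Take a counterexample $(G,O)$ of minimal degree. Dividing by the normal core of $K$ changes neither the degree nor the rank, so we may assume that this core is trivial.

For each $x$, the pair $(L(x),\bar O)$ is again a counterexample, so $\delta(L(x))=\delta(G)$. By Proposition \ref{descent}(iii), all the groups $\con_x^\pm$ are trivial. Hence $P_x^\pm=\Lev(x)=L(x)$, and a subgroup $V$ tidy for $x$ satisfies $V=V_+V_-=V_0$. Thus $x$ normalises $V$. It follows that $\Lev(x)$ is open and that every element of $xV$ is parallel to $x$. In particular, the compact set $S$ meets only finitely many parallelism classes.

Let $(G_0,O_0)=(G,O)$. As long as some $x_j\in S\cap G_j$ is not $O_j$-periodic, put $G_{j+1}=G_j\cap\Lev(x_j)$. This open subgroup is balanced, with first generating set $S\cap G_{j+1}$. Lemma \ref{centre} gives it a pseudo-centre $O_{j+1}$ of rank $\rk O_j+1$, which contains $O_j\cap G_{j+1}$ and a positive power of $x_j$.

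The elements $x_j$ are pairwise non-parallel. Indeed, suppose that $x_i\parallel x_j$ with $i<j$, and choose $k\geq1$ with $x_i^k\in O_{i+1}$. The powers of $x_j^k$ then lie in finitely many right cosets of $O_{i+1}$. So some positive power of $x_j$ lies in $O_{i+1}\cap G_j\subseteq O_j$, contrary to the choice of $x_j$.

The process therefore stops at some pair $(G_j,O_j)$. By Proposition \ref{cover}, $O_j$ has finite index in $G_j$. Hence $G_j$ has a compact open normal subgroup $W$ such that $\Gamma=G_j/W$ has a normal subgroup $\Lambda\cong\Z^r$ of finite index, where $r\geq\rk O>\delta(G)$.

Let $Z$ be the centraliser of $\Lambda$ in $\Gamma$. Choose $\lambda\in\Lambda$ fixed by no non-trivial element of the finite group $\Gamma/Z$, and let $x\in G_j$ lift $\lambda$. An element of $\Gamma$ has finitely many $\langle\lambda\rangle$-conjugates if and only if it centralises a positive power of $\lambda$, that is, if and only if it lies in $Z$. So the Levi quotient of $x$ in $G_j$ is the preimage of $Z$.

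By Proposition \ref{descent}, this preimage is generated by at most $\delta(G)$ cosets of a compact subgroup. On the other hand, the transfer $z\mapsto z^{[Z:\Lambda]}$ is a homomorphism from $Z$ onto a finite-index subgroup of $\Lambda$. Thus $r\leq\delta(G)$, a contradiction.
\end{proof}

We call the non-negative integer $\delta(G)-\rk O$ the \textbf{defect} of $(G,O)$. By Proposition \ref{descent} and Lemma \ref{centre}, if $x$ is not $O$-periodic, then $L(x)$ is balanced and has a pseudo-centre of strictly smaller defect.

\subsection{Proof of Theorem \ref{thmB}}

The next lemma allows us to use a single toral subgroup. Its last step adapts an argument of Reid and Willis on cocompact subgroups \cite{Rei16}.

\begin{lemma}\label{single}
Let $G$ be balanced, $A\leq G$ be toral and $x\in G$. Then $A\subseteq C\Lev(x)\,C$ for some compact set $C$.
\end{lemma}
\begin{proof}
Let $A$, $V$, $M$ and $\rho_j$ be as in Lemma \ref{toral}. Choose $a\in A$ with $\rho_j(a)\neq0$ for all $j$, and let $H=\Lev(a)$. This group contains $A$.

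We first show that $M$ is open in $H$. Let $b\in A$, and put $g=a^nb$ and $h=b^{-1}a^n$. For large $n$, \eqref{eqscale} gives $\scl(g)\scl(h)=\scl(a^{2n})$. Therefore
\[[V:V\cap h^{-1}Vh\cap a^{-2n}Va^{2n}]\leq\scl(h)\scl(g)=[V:V\cap a^{-2n}Va^{2n}].\]
So $V\cap a^{-2n}Va^{2n}\subseteq h^{-1}Vh=a^{-n}bVb^{-1}a^n$. The group $V\cap H=\bigcap_{i\in\Z}a^iVa^{-i}$ is normalised by $a$, so it lies in $bVb^{-1}$. As $b$ was arbitrary, $V\cap H=M$.

Let $b_1,\dots,b_r$ generate $A$ modulo $M$. The group $H\cap P^+_{b_i}$ is open in $H$, since it contains $M$. It is cocompact in $H$ by Proposition \ref{descent}(i), applied in the balanced group $L(a)$. Let $H_1$ be a normal subgroup of finite index in $H$ contained in all these groups. Conjugation by $b_i$ permutes the discrete set $H_1M/M$ with finite backward orbits, hence with finite orbits. Since $A=M\langle b_1\rangle\cdots\langle b_r\rangle$, every element of $H_1$ has a bounded $A$-conjugacy class.

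Let $W$ be tidy for $x$. As $W\backslash G/P_a^+$ is finite, we have $wx^{i+k}P_a^+=x^iP_a^+$ for some $w\in W$, $i\geq0$ and $k\geq1$. So $wx^k$ is conjugate to some $y\in P_a^+$. The conjugates $a^{-n}ya^n$ accumulate at some $l\in H$. Applying Lemma \ref{shadow}(i) to $x^k$ and to $l$, we see that $x^k$ is parallel to a conjugate of $l$.

Choose $m\geq1$ with $l^m\in H_1$. Then $\Lev(l^m)=\Lev(l)$ is conjugate to $\Lev(x^k)=\Lev(x)$. We conclude by Lemma \ref{shadow}(ii), applied to $l^m$ and to the closure $Y$ of its $A$-conjugacy class.
\end{proof}

\begin{theorem}\label{CAC}
If $G$ is balanced, then $G=CAC$ for some compact set $C$ and some toral subgroup $A$.
\end{theorem}
\begin{proof}
We argue by induction on the defect of $(G,O)$, where $O$ is a pseudo-centre. Let $x_1,\dots,x_k$ be given by Proposition \ref{cover}. The group $O$ has a toral subgroup $A_0$ of finite index, which settles the case $k=0$.

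Suppose that $k\geq1$. The statement holds for each $L(x_i)$ by induction. Since $\nub(x_i)$ is compact, taking preimages gives $\Lev(x_i)=C_iA_iC_i$ with $C_i$ compact and $A_i$ toral. By Lemma \ref{single}, the groups $A_0,\dots,A_k$ all lie in $C'\Lev(x_1)C'$ for some compact set $C'$. So we may take $A=A_1$.
\end{proof}

Theorem \ref{thmB} follows from Example \ref{exGelfand}, Proposition \ref{descent}(i) and Theorem \ref{CAC}.

\section{Balanced groups are uniformly admissible}\label{adm}

We now turn to Theorem \ref{thmA}. Two more ingredients are needed: a spanning set for $\D(G,U)$ and a finiteness statement on polynomial identities.

\subsection{Spanning the Hecke algebra by cones}

In Bernstein's proof, the dominant elements of a torus multiply in $\D(G,U)$ as they do in $G$. In our setting an element need not have small tidy subgroups. We get around this by decomposing along the representations of the compact part of a toral subgroup.

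\begin{definition}
A \textbf{cone} is a pair $(\Sigma,V)$ as follows. The monoid $\Sigma\subseteq G$ is generated by a compact subgroup $M$ and finitely many elements $x_1,\dots,x_k$, its \textbf{generators}, which normalise $M$ and commute modulo $M$. The subgroup $V$ is compact open, and $b\mapsto e_Vbe_V$ is multiplicative on $\Sigma$.
\end{definition}

\begin{proposition}\label{cones}
Suppose that $G=CAC$ with $C$ compact and $A$ toral, and let $U$ be a compact open subgroup. Then $\D(G,U)$ is contained in a finite sum of spaces
\[\operatorname{span}\{t\,e_Vbe_V\,t':b\in\Sigma\},\]
where $(\Sigma,V)$ is a cone and $t,t'\in\D(G)$. In particular, $\D(G,U)$ is contained in a finitely generated subalgebra of $\D(G)$.
\end{proposition}
\begin{proof}
Let $A$, $M$ and $\rho_j$ be as in Lemma \ref{toral}, and call $V_A$ the common tidy subgroup. There are only finitely many measures $e_Uc$ and $ce_U$ with $c\in C$. Choose a compact open subgroup $U_1$, normalised by $M$, under which they are all bi-invariant. It is then enough to treat the elements $e_{U_1}ae_{U_1}$ with $a\in A$.

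For an irreducible representation $\tau$ of $M$, let $e_\tau$ be the corresponding central idempotent measure on $M$. The group $A$ permutes these representations, with $ae_\tau a^{-1}=e_{a\cdot\tau}$. Let $A_\tau\supseteq M$ be the stabiliser of $\tau$. Let $F$ be the finite set of those $\tau$ that are trivial on $M\cap U_1$. Since $e_{M\cap U_1}=\sum_{\tau\in F}e_\tau$, we have
\[e_{U_1}ae_{U_1}=\sum_{\tau\in F,\ a\cdot\tau\in F}e_{U_1}a\,e_\tau e_{U_1}.\]
For fixed $\tau$, the elements $a$ with $a\cdot\tau\in F$ form finitely many cosets $a_0A_\tau$. For $a=a_0b$ with $b\in A_\tau$, the term of index $\tau$ is $tbt'$, where $t=e_{U_1}a_0e_\tau$ and $t'=e_\tau e_{U_1}$.

The group $A_\tau$ is the union, over all choices of signs $\epsilon_j$, of the monoids
\[\Sigma=\{b\in A_\tau:\epsilon_j\rho_j(b)\geq0\text{ for all }j\}.\]
Fix one of them. By Gordan's lemma, it is generated by $M$ and finitely many elements $x_1,\dots,x_k$. By \eqref{eqscale}, the scale is multiplicative on $\Sigma$. We must find $V$ such that $te_V=t$, $e_Vt'=t'$ and $(\Sigma,V)$ is a cone.

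The kernel $M_\tau$ of $\tau$ is open in $M$ and normal in $A_\tau$. It fixes $t$ on the right and $t'$ on the left. Choose a compact open subgroup $W$ that does the same, is normalised by $M$, and satisfies $W\cap M\subseteq M_\tau$. Let $\phi:MW\to M/M_\tau$ be the natural homomorphism, whose kernel is $M_\tau W$. For each $i$, the set
\[\{v\in MW\cap x_i^{-1}MWx_i:\ \phi(x_ivx_i^{-1})=x_i\phi(v)x_i^{-1}\}\]
is an open subgroup containing $M$. By compactness, some finite intersection $V'$ of $A$-conjugates of $V_A$ lies in $MW$ and in all these subgroups. By \ref{T2}, $V'$ is tidy for each $x_i$.

Let $V=V'\cap\ker\phi$. This group is normalised by $M$, and we have $te_V=t$ and $e_Vt'=t'$. By the choice of $V'$, we have $V\cap x_i^{-1}V'x_i=V\cap x_i^{-1}Vx_i$. Hence
\[[V:V\cap x_i^{-1}Vx_i]\leq[V':V'\cap x_i^{-1}V'x_i]=\scl(x_i).\]
Now let $b=y_1\cdots y_n$ with each $y_l\in M\cup\{x_1,\dots,x_k\}$. Then
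\[|V\backslash Vy_1V\cdots Vy_nV|\leq\prod_l\scl(y_l)=\scl(b)\leq|V\backslash VbV|,\]
so $Vy_1V\cdots Vy_nV=VbV$. A double coset carries a unique $V$-bi-invariant probability measure. Thus $e_Vy_1e_V\cdots e_Vy_ne_V=e_Vbe_V$, and $(\Sigma,V)$ is a cone.

For the last assertion, take as generators the finitely many elements $t$, $t'$, $e_Vx_ie_V$ and $e_Vme_V$ with $m\in M$.
\end{proof}

\subsection{Finitely many identities suffice}

Let $\mathcal F=\C\langle X_1,\dots,X_d\rangle$ be the free unital algebra, with the involution given by $X_l^*=X_l$. Let $\mathcal I_m\subseteq\mathcal F$ be the ideal of polynomials vanishing identically on $\Mat_m(\C)$. Thus $\mathcal F=\mathcal I_0\supseteq\mathcal I_1\supseteq\cdots$.

\begin{proposition}\label{finite}
For each $m\geq0$ there is a finite subset $\Phi_m\subseteq\mathcal I_m$ with the following property. If all elements of $\Phi_m$ vanish at a tuple $a=(a_1,\dots,a_d)$ of bounded self-adjoint operators on a Hilbert space, then all elements of $\mathcal I_m$ vanish at $a$.
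\end{proposition}

We use three classical facts, for which we refer to \cite[Chapters 9 and 13]{MR01}.
\begin{itemize}
\item A simple module over a finitely generated complex algebra satisfying $\St_{2m}$ has dimension at most $m$ (Kaplansky).
\item The Jacobson radical of a finitely generated complex algebra is nil (Amitsur).
\item There is a multilinear polynomial $g(b_1,\dots,b_{m^2};y)$, alternating in the $b_i$, whose values on $\Mat_m(\C)$ are scalars and are not all zero (Razmyslov). Here $y$ is a finite tuple of further variables.
\end{itemize}
As in the usual proof of the Artin--Procesi theorem, we note that
\begin{equation}\label{eqcramer}
g(b;y)\,w-\sum_{i=1}^{m^2}g(b_1,\dots,b_{i-1},w,b_{i+1},\dots,b_{m^2};y)\,b_i
\end{equation}
vanishes on $\Mat_m(\C)$, because it is alternating in $m^2+1$ variables. We call the $m^2+1$ values of $g$ in \eqref{eqcramer} its coefficients.

\begin{proof}[Proof of Proposition \ref{finite}]
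Take $\Phi_0=\{1\}$, and suppose that $\Phi_{m-1}$ has been constructed. Let $\mathcal J$ be the ideal generated by $\mathcal I_m$ and all the values of $g$ on $\mathcal F$. A simple module over $\mathcal F/\mathcal J$ has dimension at most $m$. Dimension $m$ is excluded, since $\mathcal F$ would then map onto $\Mat_m(\C)$, where $g$ does not vanish. So $\mathcal I_{m-1}$ maps into the Jacobson radical of $\mathcal F/\mathcal J$. For each $f\in\Phi_{m-1}$ we can therefore write
\begin{equation}\label{eqnil}
(f^*f)^n=r_f+\sum_j u_j\,g(\beta_j)\,u_j'.
\end{equation}
Here $n\geq1$, $r_f\in\mathcal I_m$, $u_j,u_j'\in\mathcal F$, and the $\beta_j$ are finitely many tuples of elements of $\mathcal F$.

We put all the $r_f$ in $\Phi_m$. For each tuple $\beta=(b;y)$ occurring in some equation \eqref{eqnil}, and each $w$ equal to $1$ or to some $X_lb_i$, we also include the element \eqref{eqcramer} and the commutators of its coefficients with $X_1,\dots,X_d$. This defines a finite subset of $\mathcal I_m$.

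Suppose that $\Phi_m$ vanishes at $a$. The irreducible representations of the unital $C^*$-algebra generated by $a$ separate its points, so we may assume that $a$ acts irreducibly. By Schur's lemma, all the coefficients above take scalar values at $a$.

If every $g(\beta)$ vanishes at $a$, then \eqref{eqnil} shows that $f(a)^*f(a)$ is nilpotent for each $f\in\Phi_{m-1}$. So $f(a)=0$. By induction, $\mathcal I_{m-1}$ vanishes at $a$, and hence so does $\mathcal I_m$.

Otherwise $g(\beta)(a)\neq0$ for some $\beta=(b;y)$. By \eqref{eqcramer}, the span of the $m^2$ operators $b_i(a)$ contains the identity and is stable under left multiplication by each $a_l$. The irreducible $*$-algebra generated by $a$ thus has dimension at most $m^2$. The Hilbert space has dimension at most $m$, and $\mathcal I_m$ vanishes at $a$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

By Example \ref{exGelfand}, it is enough to prove the following statement.

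\begin{theorem}
Every balanced group is uniformly admissible.
\end{theorem}
\begin{proof}
We argue by induction on the defect of $(G,O)$, where $O$ is a pseudo-centre. We may thus assume that $L(x)$ is uniformly admissible whenever $x$ is not $O$-periodic. Fix a compact open subgroup $U$.

\emph{Step 1: an ideal of cusp forms.} By Theorem \ref{CAC} and Proposition \ref{cones}, $\D(G,U)$ lies in the algebra generated by finitely many elements $a_1,\dots,a_d\in\D(G)$. Taking real and imaginary parts, we may assume that they are self-adjoint. Choose a compact open normal subgroup $W$ of $O$ such that $W\leq U$ and all the $a_l$ lie in $\D(G,W)$.

Apply Proposition \ref{cones} again, this time to $W$. Among the generators of the resulting cones, let $\mathcal X$ be the finite set of those that are not $O$-periodic. Put
\[I=\bigcap_{x\in\mathcal X}I_x(W),\]
with $I=\D(G,W)$ if $\mathcal X$ is empty. By Proposition \ref{descent}(i) and Lemma \ref{quotientPI}, there is an $m\geq1$ such that $\D(G,W)/I$ satisfies all the identities of $\Mat_m(\C)$.

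\emph{Step 2: for each $f\in I$, there is a compact set $C$ such that every element of $\D(G,W)f$ is supported in $CO$.} The space $\D(G,W)f$ lies in the span of the elements $t\,e_Vbe_V\,t'f$, where $(\Sigma,V,t,t')$ runs over a finite family and $b\in\Sigma$. Write $b\in x_1^{n_1}\cdots x_k^{n_k}M$, where $x_1,\dots,x_k$ are the generators of $\Sigma$ and $n_i\geq0$.

Suppose that $x_i\in\mathcal X$. We have $b=b'x_i^{n_i}$ with $b'\in\Sigma$, so
\[e_Vbe_Vt'f=(e_Vb'e_V)(e_Vx_i^{n_i}e_Vt'f).\]
By Lemma \ref{vanish}, this is zero as soon as $n_i$ exceeds a bound that does not depend on $b'$. If $x_i\notin\mathcal X$, the powers of $x_i$ lie in finitely many left cosets of $O$. Since $O$ is commensurated, the elements $b$ that contribute, and then the supports of the corresponding terms, lie in finitely many left cosets of $O$.

\emph{Step 3: for each $f\in I$, there is an integer $k_f$ such that $\dim\Hr^W\leq k_f$ for every irreducible $\pi$ with $\pi(f)\neq0$.} Let $\Lambda$ be an abelian subgroup of finite index in $O/W$. Then $R=\C[\Lambda]$ is a commutative Noetherian subalgebra of $\D(G,W)$. By Step 2, $J=\D(G,W)fR$ is a submodule of the finitely generated right $R$-module $\C[CO/W]$. So $J$ has a finite number $k_f$ of generators.

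The algebra $\D(G,W)$ acts on the left of $J$ by $R$-endomorphisms. By \ref{P2}, every value $h$ of $\St_{2k_f}$ on $\D(G,W)$ satisfies $h\,\D(G,W)f=0$. If $\pi(f)\xi\neq0$, then $\pi(\D(G,W)f)\xi$ is dense in $\Hr^W$, so $\pi(h)=0$. The claim follows from \ref{P1}.

\emph{Step 4: conclusion.} Let $\Phi_m$ be given by Proposition \ref{finite}, and let $f_1,\dots,f_r$ be the values of its elements at $(a_1,\dots,a_d)$. By the choice of $m$, they lie in $I$. Let $\pi$ be irreducible.

If $\pi(f_i)\neq0$ for some $i$, then $\dim\Hr^U\leq\dim\Hr^W\leq k_{f_i}$. Otherwise $\Phi_m$ vanishes at the self-adjoint operators $\pi(a_l)$ on $\Hr^W$, and so does all of $\mathcal I_m$. Every value of $\St_{2m}$ on $\mathcal F$ lies in $\mathcal I_m$. Thus the algebra generated by the $\pi(a_l)$ satisfies $\St_{2m}$, and so does its subalgebra $\pi(\D(G,U))$. By \ref{P1}, $\dim\Hr^U\leq m$. In all cases,
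\[\dim\Hr^U\leq\max\{m,k_{f_1},\dots,k_{f_r}\},\]
and this bound does not depend on $\pi$.
\end{proof}

\section{Groups of automorphisms of trees}\label{trees}

We end with the proof of Theorem \ref{thmC}, which is independent of Sections \ref{dyn} to \ref{adm}. A sheaf $\mathcal S$ on a tree consists of vector spaces attached to the vertices and edges, called stalks, together with a linear map $\mathcal S_w\to\mathcal S_\varepsilon$ whenever the vertex $w$ lies on the edge $\varepsilon$. The space $H^0_c(\mathcal S)$ consists of the finitely supported families of vertex values that agree along every edge. We use the following result; see also its recent refinement \cite{JW26}.

\begin{theorem}[{Weissman \cite[Section 2.5]{Wei19}}]\label{weissman}
Let $G$ act on a tree with finitely many orbits of vertices, and let $\mathcal S$ be a $G$-equivariant sheaf with finite-dimensional stalks. If $H_c^0(\mathcal S)$ is irreducible, then it is compactly induced from the stabiliser of a vertex or of an edge.
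\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmC}]
We use the following standard facts, see \cite[Lemma 3.1.1]{BM00} and \cite[Section 3.2]{Sem23}. The group $G$ is unimodular and edge-transitive, and each vertex stabiliser is transitive on $\partial T$. If $v$ is the vertex fixed by $K$, there is a translation $x\in G$ along an axis through $v$ whose step is the least distance between distinct vertices of $Gv$. Moreover $G=\bigcup_{n\geq0}Kx^nK$.

The groups $P_x^\pm$ are the stabilisers of the two ends of the axis. Hence $G=P^-K$ and $\Lev(x)\subseteq\langle x\rangle K$. By \ref{T4}, $G=N^-\langle x\rangle K$.

Let $W=\ker\sigma$ and let $e\in\C[K/W]\subseteq\D(G,W)$ be a minimal projection associated with $\sigma$. The multiplicity of $\sigma$ in $\pi$ is $\dim\pi(e)\Hr$.

\emph{Case 1: $\pi$ vanishes on $I_x(W)$.} Since $G=N^-\langle x\rangle K$, the $\C[x^{\pm1}]$-module $\C[N^-\backslash G/W]e$ is generated by the image of $\C[K/W]e$, a space of dimension $\dim\sigma$. By \ref{P2}, the values of $\St_{2\dim\sigma}$ on $e\D(G)e$ lie in $I_x(W)$. Now \ref{P1} gives $\dim\pi(e)\Hr\leq\dim\sigma$.

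\emph{Case 2: $\pi(f)\xi\neq0$ for some $f\in I_x(W)$ and $\xi\in\Hr$.} For every open normal subgroup $V$ of $K$, the space $e_V\D(G)f$ is spanned by the elements $\kappa e_Vx^n\kappa'f$ with $\kappa,\kappa'\in K$ and $n\geq0$. It is finite-dimensional by Lemma \ref{vanish}. The representation $\D(G)f\subseteq\C[G/W]$ is therefore admissible. It has an invariant inner product, so it is a direct sum of irreducible subrepresentations. The map $t\mapsto\pi(t)\xi$ is non-zero on one of them, say $E$, and embeds $E$ densely in $\Hr$. Hence $\dim\pi(e)\Hr=\dim eE$.

Let $p$ be the orthogonal projection of $\ell^2(G/W)$ onto the closure of $E$. It is $G$-equivariant. Since $E^W$ is finite-dimensional, $p$ maps the Dirac function at $W$ into $E^W$. It follows that $E=\{\varphi\in\C[G/W]:p\varphi=\varphi\}$. It also follows that, for some $R\geq1$, the value $(p\varphi)(gW)$ depends only on the restriction of $\varphi$ to $B_{gv}$, where
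\[B_w=\{hW:d_T(hv,w)\leq R\}.\]

Define a $G$-equivariant sheaf by $\mathcal S_w=E|_{B_w}$ and $\mathcal S_{\{w,w'\}}=E|_{B_w\cap B_{w'}}$, with the restriction maps. For each coset $hW$, the vertices $w$ with $hW\in B_w$ form a ball. So an element of $H_c^0(\mathcal S)$ glues to a finitely supported function $\varphi$ on $G/W$. This function agrees with an element of $E$ on each $B_w$, whence $p\varphi=\varphi$. Thus $H_c^0(\mathcal S)=E$.

By Theorem \ref{weissman}, $E$ is compactly induced from a representation $\tau$ of the stabiliser $J$ of a vertex or an edge, and $\tau$ must be irreducible. In other words $E\cong\D(G)e'$, where $e'\in\D(J)$ is a minimal projection associated with $\tau$. By Schur's lemma, $e'\D(G)e'=\C e'$. We can therefore choose a basis $t_1,\dots,t_n$ of $e\D(G)e'\cong eE$ with $t_i^*t_j=\delta_{ij}e'$. Then $e-\sum_it_it_i^*$ is a projection.

Let $\mu$ be a Haar measure, and let $\tr(t)$ be the value at $1$ of the density of $t\in\D(G)$. As $G$ is unimodular, this is a positive trace. We obtain
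\[n\,\frac{\dim\tau}{\mu(J)}=n\tr(e')\leq\tr(e)=\frac{\dim\sigma}{\mu(K)}.\]
The pointwise stabiliser of an edge has index at most $2$ in the stabiliser of that edge, and index $\deg(w)$ in the stabiliser of an endpoint $w$. As $v$ has maximal degree, $\mu(J)\leq\mu(K)$. Hence $n\leq\dim\sigma$.

Finally, for every open subgroup $U\leq K$ we get $\dim\Hr^U\leq\sum_\sigma\dim\sigma\cdot\dim\sigma^U=[K:U]$.
\end{proof}

\end{document}
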